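\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Ratner theorem for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Ratner's joining theorem in holomorphic dynamics. Let $f$ be a subhyperbolic rational map which is not Latt\`es and whose Julia set is not a circle or an arc. The translations of the plane act on the space $X_f$ of blow-ups of its measure of maximal entropy. In Sullivan's dictionary, this is the horospherical action of $f$.

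We show that every ergodic joining of two such actions is either the product or is carried by the graph of a translation. The second case occurs exactly when a product of iterates of the two maps has an invariant algebraic curve dominating both factors. No regularity is assumed on the joining. When the Julia sets are the whole sphere, we classify the invariant measures and the orbit closures on all finite products. In particular, these actions have minimal self-joinings of all orders. We also obtain an equidistribution theorem along arbitrary holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Joinings of horospherical actions}
Ratner \cite{Rat83} discovered that horocycle flows can be coupled in very few ways. An ergodic joining of two finite-volume horocycle flows is either the product or is carried by an algebraic correspondence. The hypothesis is purely measure-theoretic, and the conclusion is algebraic. Mohammadi and Oh \cite{MO} proved the corresponding theorem for geometrically finite Kleinian groups of infinite covolume, where the product is no longer a joining.

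Bianchi and He \cite{BH} recently proposed looking for a theory of this kind for rational maps. They considered the system $(f,\mu_f)$, where $\mu_f$ is the measure of maximal entropy, and proved that an ergodic joining is algebraic as soon as it charges the graph of a local biholomorphism. As they explain, this analytic hypothesis cannot be dropped, because $(f,\mu_f)$ is a Bernoulli shift. They ask what can force a merely measurable joining to be holomorphic, and what happens for more than two factors \cite[Section 9]{BH}.

The same obstruction exists on a compact hyperbolic surface. The geodesic flow is Bernoulli, and it is only the horocycle flow whose joinings are rigid. The map $f$ is the counterpart of the geodesic flow. Here we study the counterpart of the horocycle flow, and we classify its joinings with no analytic hypothesis.

\subsection{Statement of results}
A rational map $f$ of degree at least $2$ is \emph{subhyperbolic} if each critical orbit is finite or converges to an attracting cycle. All hyperbolic maps and all postcritically finite maps are subhyperbolic. We denote by $\cS$ the class of subhyperbolic maps which are not Latt\`es and whose Julia set $J(f)$ is not a circle or an arc of a circle. We write $P_f$ for the closure of the postcritical set.

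Let $D_R:=\{|t|<R\}\subset\C$. We write $\xi\propto\xi'$ when two measures differ by a positive factor, and we consider measures on $\C$ only up to such factors. A \emph{patch} of $f$ on a disc $D\subset\C$ is a non-zero measure $\xi\propto\alpha^*\mu_f$, where $\alpha\colon D\to\PP\setminus P_f$ is univalent. Set
$$X_f:=\{x:\ x \text{ is a measure on $\C$ whose restriction to every large disc $D_R$ is a patch of } f\},$$
with the topology of vague convergence up to factors. The elements of $X_f$ are the blow-ups of $\mu_f$ near points of $J(f)\setminus P_f$. The space $X_f$ is locally compact, and it is compact when $J(f)=\PP$.

The affine group of $\C$ acts on the right by $\xi p:=p^*\xi$. We write
$$u_s(t):=t+s,\qquad a_c(t):=ct,\qquad \xi_{t,r}:=\xi u_ta_r .$$
Thus $\xi_{t,r}$ is the picture of $\xi$ at the point $t$ and the scale $r\in\C^*$. The \emph{horospherical action} is the action of the translations $u_s$ on $X_f$. On a product of such spaces, ``invariant'' and ``ergodic'' refer to the diagonal action of the translations. A \emph{joining} is a non-zero invariant measure on the product whose marginals are finite on compact sets. If $J(f)=\PP$, then $X_f$ carries a unique invariant probability measure $m_f$ (Proposition \ref{prop:ue}).

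Two maps $f,g$ are \emph{related} if, for some $a,b\geq1$, the map $f^a\times g^b$ has a periodic irreducible algebraic curve in $\PP\times\PP$ which is neither vertical nor horizontal. This forces $(\deg f)^a=(\deg g)^b$. The following is our main result.

\begin{thm}\label{thm:main}
Let $f,g\in\cS$ and let $\nu$ be an ergodic joining of $X_f$ and $X_g$. Then exactly one of the following holds.
\begin{enumerate}
\item[(A)] The maps $f$ and $g$ are related, $X_f=X_g$, and $\nu$ is carried by the graph $\Delta_c:=\{(x,xu_c):x\in X_f\}$ of a translation.
\item[(B)] $J(f)=J(g)=\PP$ and $\nu$ is a multiple of $m_f\times m_g$.
\end{enumerate}
\end{thm}

Case (A) does occur for every related pair; see Corollary \ref{cor:related} and Remark \ref{rmk:exist}. Maps with $J(f)=\PP$ play the role of cocompact lattices, and for them Theorem \ref{thm:main} corresponds to \cite{Rat83}. The other maps play the role of convex cocompact groups, and for them it corresponds to \cite{MO}. For a Latt\`es map, $X_f$ is a single point. Circles and arcs correspond to Fuchsian subgroups of $\mathrm{PSL}_2(\C)$, which are also excluded in \cite{MO}.

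\subsection{Self-joinings and equidistribution}
In the compact case we can treat any number of factors.

\begin{thm}\label{thm:higher}
Let $f_1,\dots,f_n\in\cS$ have Julia set $\PP$, and let $\nu$ be an ergodic invariant probability measure on $X_{f_1}\times\dots\times X_{f_n}$. Then $\{1,\dots,n\}$ splits into blocks such that the maps in each block are related, the coordinates in each block are $\nu$-almost surely fixed translates of one another, and the blocks are independent.
\end{thm}

Hence $(X_f,m_f)$ has minimal self-joinings of all orders, and unrelated maps give disjoint actions. Moreover, a measurable isomorphism between $(X_f,m_f)$ and $(X_g,m_g)$ must be a translation. So the abstract measure-preserving action of $\C$ determines $f$ up to an algebraic correspondence.

The next result describes every orbit and every holomorphic curve.

\begin{thm}\label{thm:equi}
Let $f_1,\dots,f_n\in\cS$ have Julia set $\PP$, and set $m:=m_{f_1}\times\dots\times m_{f_n}$.
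\begin{enumerate}
\item Let $x_i\in X_{f_i}$, no two of which are translates of each other. If $t$ is uniformly distributed in $D_R$, the law of $(x_1u_t,\dots,x_nu_t)$ tends to $m$ as $R\to\infty$. In particular this orbit is dense.
\item Let $\alpha_1,\dots,\alpha_n$ be non-constant meromorphic functions near a closed disc $\overline D$. Assume that, for $i\neq j$, the image of $(\alpha_i,\alpha_j)$ lies in no algebraic curve which is preperiodic under some $f_i^a\times f_j^b$ with $a,b\geq1$. If $t$ is uniformly distributed in $D$, the law of
$$\big((\alpha_1^*\mu_{f_1})_{t,r},\dots,(\alpha_n^*\mu_{f_n})_{t,r}\big)$$
tends to $m$ as $r\to0$.
\end{enumerate}
\end{thm}

Part (2) gives a dichotomy for a single holomorphic germ $\sigma$, which is of interest even when $f=g$. Either $\sigma$ is algebraic and $\sigma^*\mu_g\propto\mu_f$, or the small-scale pictures of $\mu_f$ and $\sigma^*\mu_g$ at a random point are asymptotically independent.

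\subsection{Relation to earlier work}
Lyubich and Minsky \cite{LM} attached to $f$ a lamination by hyperbolic $3$-orbifolds, whose leaves are parametrized by meromorphic functions $\psi$ on $\C$. The elements of $X_f$ are measures of the form $\psi^*\mu_f$. One may therefore think of $X_f$ as the frame bundle of their quotient lamination, with the isolated leaves removed and with frames inducing the same measure identified. We will not use this description. Measures on these laminations were constructed in \cite{KL}. Glutsyuk \cite{Glu} proved the density of horospheres, and he reports there on joint work with Lyubich on unique ergodicity for hyperbolic and postcritically finite maps. To our knowledge, the joinings of these actions have not been classified before. Spaces of blow-ups have also been used to prove rigidity and resonance results for fractal measures \cite{Hoc,BKPW}, with dilations rather than translations as the dynamics.

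In the compact case we follow the general scheme of Ratner \cite{Rat82,Rat83}. Her rigidity theorem was adapted to variable curvature by Feldman and Ornstein \cite{FO}. Theorem \ref{thm:equi} corresponds to the equidistribution theorems of Ratner \cite{Rat91} and Shah \cite{Sha}, and Proposition \ref{prop:avoid} is modelled on the linearization method of Dani and Margulis \cite{DM}.

From complex dynamics we use Levin's theorem on symmetries of Julia sets \cite{Lev} and the local-to-global theorems of Inou \cite{Ino} and Ji--Xie \cite{JX}; see also \cite{LP,DFG}. They are stated in Theorem \ref{thm:input}. All of them start from a holomorphic map, and our task is to produce one from a measure.

\subsection{Strategy of the proof}
Two nearby points $x,x'$ of $X_f$ satisfy $x'\propto\tau^*x$ on a large disc, for a univalent map $\tau$ close to the identity. These maps replace the ambient Lie group.

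\smallskip\noindent\textbf{The non-compact case.}
We zoom out from a typical pair $(x,y)$. A ratio maximal inequality shows that the two measures in every limit have the same support, and hence are equal. The maps $\tau$ obtained at successive scales then glue to a translation.

\smallskip\noindent\textbf{The compact case.}
Ratner's method needs nearby orbits to diverge polynomially. Our maps $\tau$ are not polynomials, and a priori $\tau-\id$ could vanish to arbitrarily high order. We extend $\tau$ to the largest disc on which it stays controlled. At that scale Levin's theorem bounds $\tau-\id$ from below, and the three circles theorem gives a doubling inequality at all smaller scales. This yields polynomial divergence in the limit. It follows that a non-product joining has finite fibres and, after a translation, is invariant under dilations. There is no opposite unipotent subgroup with which to conclude. Instead we show that the inverse branches of $f$ permute the fibre. This produces a holomorphic semiconjugacy on a horseshoe, and hence an algebraic curve.

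\subsection{Organization of the paper}
Section \ref{sec:patches} describes the local structure of $X_f$. Section \ref{sec:noncompact} treats the non-compact case. Section \ref{sec:shear} proves polynomial divergence, and Section \ref{sec:compact} applies it to joinings. The main theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:further} lists some open questions.

\section{Patches and their limits}\label{sec:patches}
Throughout the paper, $f,g\in\cS$. Section \ref{subsec:limits} gives a compactness property of patches, and Section \ref{subsec:rigid} collects the rigidity statements we need.

Recall that $\mu_f$ has continuous local potentials and that $f^*\mu_f=(\deg f)\mu_f$. Thus, for non-constant holomorphic $\alpha$, the measure $\alpha^*\mu_f$ depends continuously on $\alpha$ and has support $\alpha^{-1}(J(f))$. Patches are extended by zero outside their disc. \emph{Exhausting discs} are discs $D_{R_j}$ with $R_j\to\infty$. Convergence of maps is locally uniform.

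\subsection{Rescaling limits}\label{subsec:limits}

\begin{lem}\label{lem:move}
Let $\xi\propto\alpha^*\mu_f$ be a patch on $D$, let $B\Subset D$ be a disc, and let $V$ be an open set meeting $J(f)$. Then some branch of some $f^{-k}$, $k\geq1$, maps $\alpha(B)$ into $V$. Consequently, if $\xi'\propto\alpha'^*\mu_f$ is another patch and $V'$ is an open subset of its disc meeting $\supp\xi'$, then $\xi\propto\gamma^*\xi'$ on $B$ for a univalent map $\gamma=\alpha'^{-1}\circ f^{-k}\circ\alpha\colon B\to V'$.
\end{lem}

\begin{proof}
The domain $\alpha(D)$ is simply connected and avoids $P_f$, so all inverse branches are defined on it. They shrink its compact subsets to points, and the preimages of a point of $\alpha(D)\cap J(f)$ are dense in $J(f)$.
\end{proof}

\begin{lem}\label{lem:zalcman}
Let $z_j\in J(f)$ be a bounded sequence in $\C$ and let $\rho_j\to0$ in $\C^*$. After extraction, there are integers $k_j$, a non-constant meromorphic function $\psi$ on $\C$, and univalent maps $\tau_j\to\id$ on exhausting discs such that $f^{k_j}(z_j+\rho_jt)=\psi(\tau_j(t))$.
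\end{lem}

\begin{proof}
By subhyperbolicity \cite[\S19]{Mil}, there is $r_0>0$ with the following properties. A spherical ball of radius $2r_0$ centred in $J(f)$ contains at most one point of $P_f$. The components of its preimage under $f^k$ are small discs, mapped with uniformly bounded degree, and their diameters tend to $0$ uniformly as $k\to\infty$.

For $z\in J(f)$, let $W_k(z)$ be the component of $f^{-k}(B(f^k(z),r_0))$ containing $z$, and let $s_k(z)$ be its diameter. The Koebe theorem for maps of bounded degree gives $c>0$ and $l\geq1$ such that
$$B(z,cs_k(z))\subset W_k(z)\qquad\text{and}\qquad s_{k+l}(z)\leq s_k(z)/2 .$$
For the second estimate, note that $f^k$ maps $W_{k+l}(z)$ into $W_l(f^k(z))$, which is uniformly small for large $l$.

Let $k_j\to\infty$ be the largest integer with $s_{k_j}(z_j)\geq|\rho_j|$. Given $R$, there is $i$ such that, for large $j$, the map $\varphi_j(t):=f^{k_j-il}(z_j+\rho_jt)$ sends $D_R$ into a ball of radius $r_0$ centred in $J(f)$. Hence the maps $f^{k_j}(z_j+\rho_jt)=f^{il}\circ\varphi_j(t)$ form a normal family on $\C$, and we may assume that they converge to some $\psi$. Since $s_{k_j+1}(z_j)<|\rho_j|$, the image of a fixed disc under $f^{k_j+1}(z_j+\rho_jt)$ contains a ball of radius $r_0$. So $\psi$ is non-constant.

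We may assume that $\varphi_j\to\varphi$ on $D_R$. By a diagonal argument, it suffices to solve $\varphi_j=\varphi\circ\tau_j$ with $\tau_j\to\id$ on compact subsets of $D_R$. Near a non-critical point of $\varphi$ we use the inverse function theorem. Let $t_0$ be a critical point of $\varphi$, of local degree $e$. The critical values of the $\varphi_j$ lie in $P_f$, so for large $j$ they all equal one point $v$, and $\varphi(t_0)=v$. Near $t_0$, counting multiplicities, $\varphi_j$ has $e-1$ critical points and $e$ preimages of $v$. Hence it has a single critical point there, of local degree $e$. In a coordinate centred at $v$ we can write $\varphi=h^e$ and $\varphi_j=h_j^e$, with $h_j\to h$ univalent, and we take $\tau_j=h^{-1}\circ h_j$. These local solutions agree on overlaps away from the critical points, because $\varphi$ is locally injective there.
\end{proof}

\begin{prop}\label{prop:compact}
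Let $\xi_j$ be patches on exhausting discs whose supports meet a fixed bounded set. After extraction, there are $x\in X_f$ and univalent maps $\theta_j\to\id$ such that $\xi_j\propto\theta_j^*x$ on exhausting discs. In particular $\xi_j\to x$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:move}, we may assume that $\xi_j\propto\alpha_j^*\mu_f$ with $\alpha_j$ taking values in a fixed bounded subset of $\C$. Choose $t_j\in\supp\xi_j$ with $t_j\to t_\infty$, and set $z_j:=\alpha_j(t_j)$ and $\rho_j:=\alpha_j'(t_j)$. Then $\rho_j\to0$ by Cauchy's estimate, and $(\alpha_j(t)-z_j)/\rho_j\to t-t_\infty$ by Koebe's theorem. Lemma \ref{lem:zalcman} gives $\xi_j\propto\theta_j^*x$ with $x:=(\psi^*\mu_f)u_{-t_\infty}$. Finally $x\propto(\theta_j^{-1})^*\xi_j$ on any given disc for large $j$, so $x\in X_f$.
\end{proof}

It follows that $X_f$ is non-empty and that the sets
$$X_f^\rho:=\{x\in X_f:\supp x\cap\overline{D_\rho}\neq\emptyset\}$$
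are compact. Their interiors exhaust $X_f$. We also record a consequence which we use repeatedly. If two sequences $\xi_j,\xi'_j$ as in the proposition converge to $x$ and $xu_c$, then after extraction $\xi_j'\propto\tau_j^*\xi_j$ on exhausting discs, with $\tau_j\to u_c$.

\subsection{Local rigidity}\label{subsec:rigid}
The maps in $\cS$ are non-exceptional and topologically Collet--Eckmann, and their Julia sets are either $\PP$ or nowhere smooth. For such maps, the results we quote read as follows.

\begin{thm}\label{thm:input}
Let $f,g\in\cS$.
\begin{enumerate}
\item \textup{(Levin \cite{Lev}; see \cite[Theorem 3.1]{JX}.)} Let $\sigma_j\to\id$ be univalent maps on a disc meeting $J(f)$, with $\sigma_j^*\mu_f\propto\mu_f$ there. Then $\sigma_j=\id$ for large $j$.
\item \textup{(\cite[Theorems 1.7 and 1.10]{JX}.)} Let $\sigma$ be univalent on a disc $U$ meeting $J(f)$, with $\sigma^{-1}(J(g))=U\cap J(f)$. Assume that $\sigma^*\mu_g\propto\mu_f$ on $U$, or that $J(f)\neq\PP$. Then the graph of $\sigma$ lies in an irreducible algebraic curve which is preperiodic under some $f^a\times g^b$.
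\item \textup{(Inou \cite{Ino}; see \cite[Theorem 2.1]{JX}.)} Let $U'\subset U$ be open sets, with $U$ connected, such that $f\colon U'\to U$ is non-injective and has a repelling fixed point. If $h\colon U\to\PP$ is non-constant and holomorphic, and $h\circ f=g\circ h$ on $U'$, then the graph of $h$ lies in an irreducible algebraic curve invariant under $f\times g$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:cont}
Let $\alpha,\beta$ be non-constant meromorphic functions on a connected Riemann surface $\Omega$. Consider the following conditions.
\begin{enumerate}[\upshape(i)]
\item On some open set, $\alpha^*\mu_f$ and $\beta^*\mu_g$ are non-zero and proportional.
\item $J(f)\neq\PP$, and on some open set these two measures have the same non-empty support.
\item The image of $(\alpha,\beta)$ lies in an irreducible curve preperiodic under some $f^a\times g^b$.
\end{enumerate}
Each of \textup{(i)} and \textup{(ii)} implies \textup{(iii)}, and \textup{(iii)} implies that $\alpha^*\mu_f\propto\beta^*\mu_g$ on all of $\Omega$.
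\end{lem}

\begin{proof}
For the first assertion, apply Theorem \ref{thm:input}(2) to $\beta\circ\alpha^{-1}$ near a point of the support where $\alpha$ and $\beta$ are unramified.

For the second, we compose $\alpha$ and $\beta$ with iterates and enlarge $a,b$, so that the curve is invariant. Its normalization carries a self-map $G$ and projections $\pi_1,\pi_2$ with $\pi_1\circ G=f^a\circ\pi_1$ and $\pi_2\circ G=g^b\circ\pi_2$. So $G$ has degree $e=(\deg f)^a=(\deg g)^b\geq2$. The normalized measures $\pi_1^*\mu_f$ and $\pi_2^*\mu_g$ are both multiplied by $e$ under $G^*$. Their difference is $dd^cv$ with $v$ continuous, and after adding a constant we have $v\circ G=ev$. Hence $v=0$. We conclude by pulling back to $\Omega$.
\end{proof}

In particular, two patches on the same disc, or two elements of $X_f\cup X_g$, which are non-zero and proportional on an open set are proportional everywhere.

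\begin{cor}\label{cor:related}
If $X_f\cap X_g\neq\emptyset$, then $f$ and $g$ are related. If $f$ and $g$ are related, then every patch of $f$ restricts to a patch of $g$ on each relatively compact disc meeting its support, and $X_f=X_g$.
\end{cor}

\begin{proof}
The first assertion follows from Lemma \ref{lem:cont}. If $f$ and $g$ are related, the same lemma gives a biholomorphism $\sigma\colon V\to V'$ with $\sigma^*\mu_g\propto\mu_f$, where $V$ meets $J(f)$. As $P_g$ is countable, we may assume that $V'$ avoids it. Now use Lemma \ref{lem:move} to move any patch of $f$ into $V$.
\end{proof}

\begin{lem}\label{lem:unique}
Let $\xi_j\to x\in X_f$ be patches on exhausting discs. Let $\tau_j,\tau_j'\to\id$ be holomorphic on a disc meeting $\supp x$, with $\tau_j^*\xi_j\propto\tau_j'^*\xi_j$ there. Then $\tau_j=\tau'_j$ for large $j$. Moreover, the translations act freely on $X_f$.
\end{lem}

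\begin{proof}
It suffices to argue along a subsequence. Write $\xi_j\propto\theta_j^*x$, and $x\propto\alpha^*\mu_f$ on a large disc. Then Theorem \ref{thm:input}(1) applies to $(\alpha\theta_j\tau_j')\circ(\alpha\theta_j\tau_j)^{-1}$.

Suppose that $xu_s=x$. Then $xa_j$ is fixed by $u_{s/j}$, and the sequence $(xa_j)_{j\geq1}$ is relatively compact. The first assertion gives $s=0$.
\end{proof}

\section{Joinings in the non-compact case}\label{sec:noncompact}
In this section we prove Theorem \ref{thm:main} when one of the Julia sets is not the sphere. We denote area by $|\cdot|$.

\begin{thm}\label{thm:noncompact}
Assume that $J(f)\neq\PP$, and let $\nu$ be a joining of $X_f$ and $X_g$. Then $X_f=X_g$ and, for $\nu$-almost every $(x,y)$, the measure $y$ is a translate of $x$.
\end{thm}

A \emph{blow-down} of $(x,y)$ is a limit of $(xa_{R_j},ya_{R_j})$ with $R_j\to\infty$. Every sequence $R_j\to\infty$ has a subsequence giving a blow-down. Translating $(x,y)$ does not change its blow-downs.

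\begin{lem}\label{lem:blowdown}
For $\nu$-almost every $(x,y)$, each blow-down $(x_\infty,y_\infty)$ satisfies $\supp x_\infty=\supp y_\infty$.
\end{lem}

\begin{proof}
We prove that $\supp x_\infty\subset\supp y_\infty$. The argument does not use $J(f)\neq\PP$, so the other inclusion follows by symmetry.

Set $A:=X_f^1\times X_g$ and $A_\rho:=X_f^1\times(X_g\setminus X_g^\rho)$. Then $\nu(A)<\infty$, so $\nu(A_\rho)\to0$ as $\rho\to\infty$. Let $E=E(\rho,\varepsilon)$ be the set of $w\in A$ for which the inequality
\begin{equation}\label{eq:ratio}
|\{t\in D_R:wu_t\in A_\rho\}|\leq\varepsilon\,|\{t\in D_R:wu_t\in A\}|
\end{equation}
fails for some $R>0$. The ratio maximal inequality \cite{Bec} gives $\nu(E)\leq C\nu(A_\rho)/\varepsilon$ with $C$ universal. Let us recall the proof. If $E'$ is defined using only the radii $R\leq R_0$, the Besicovitch covering theorem gives, for every $w$ and $L$,
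$$|\{t\in D_L:wu_t\in E'\}|\leq(C/\varepsilon)\,|\{t\in D_{L+R_0}:wu_t\in A_\rho\}|.$$
We integrate in $w$, then let $L\to\infty$ and $R_0\to\infty$.

Hence almost every $w\in A$ has the following property: for each $\varepsilon$ there is $\rho$ such that \eqref{eq:ratio} holds for all $R$. Every orbit spends positive time in $A$, so almost every point has a translate with this property. We may therefore assume that $w=(x,y)$ has it.

Let $(x_\infty,y_\infty)$ be the blow-down along $R_j$. Suppose that a disc $V$ meets $\supp x_\infty$ and that $\overline V\cap\supp y_\infty=\emptyset$. Choose $L$ with $V\subset D_L$, and let $S_j$ be the closed $1/R_j$-neighbourhood of $\supp(xa_{R_j})$. By Proposition \ref{prop:compact}, the distance from $R_jV$ to $\supp y$ tends to infinity. So \eqref{eq:ratio} gives
\begin{equation}\label{eq:small}
|S_j\cap V|\,/\,|S_j\cap D_L|\to0.
\end{equation}

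On the other hand, Lemma \ref{lem:move} gives a univalent map $\gamma$ from $D_{L+3}$ into an arbitrarily small disc $V'\Subset V$, with $\gamma^*x_\infty\propto x_\infty$. By Cauchy's estimate we may assume that $|\gamma'|<1/2$ on $D_{L+2}$. Write $xa_{R_j}\propto\theta_j^*x_\infty$ and set $\gamma_j:=\theta_j^{-1}\gamma\theta_j$. On $D_{L+1}$, the map $\gamma_j$ preserves $xa_{R_j}$ up to a factor and tends to $\gamma$. So for large $j$ it is an injective contraction which maps $S_j\cap D_L$ into $S_j\cap V$, and its derivative is bounded below independently of $j$. This contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncompact}]
Take $(x,y)$ as in Lemma \ref{lem:blowdown}. By Lemma \ref{lem:cont}, each blow-down satisfies $x_\infty=y_\infty$. So $X_f=X_g$ by Corollary \ref{cor:related}.

Since all blow-downs lie on the diagonal, Proposition \ref{prop:compact} gives maps $\tau_j\to\id$ on $D_3$, defined for all large $j$, with $ya_{2^j}\propto\tau_j^*(xa_{2^j})$. The map $t\mapsto2\tau_{j+1}(t/2)$ satisfies the same relation as $\tau_j$. By Lemma \ref{lem:unique}, the two coincide for large $j$. Hence the maps $2^j\tau_j(t/2^j)$ glue to an entire function $\tau$ with $y\propto\tau^*x$ and $\tau(t)-t=o(|t|)$. Such a function is a translation.
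\end{proof}

\begin{rmk}\label{rmk:exist}
The space $X_f$ always carries a non-zero invariant measure which is finite on compact sets. Fix $x\in X_f$ and let $v(R)$ be the area of $\{t\in D_R:xu_t\in X_f^1\}$. Since $v(R)\leq\pi R^2$, there are $R_j\to\infty$ with $v(R_j+j)/v(R_j-j)\to1$. The measures $v(R_j)^{-1}\int_{D_{R_j}}\delta_{xu_t}\,dt$ give mass $1$ to $X_f^1$. They are bounded on each $X_f^\rho$ and asymptotically invariant, because the $\rho$-neighbourhood and the $1$-neighbourhood of a set have locally comparable areas. Any limit has the required properties.
\end{rmk}

\section{Polynomial divergence of nearby orbits}\label{sec:shear}
In Sections \ref{sec:shear} and \ref{sec:compact} all Julia sets are equal to $\PP$. Thus patches have full support in their discs, and $X:=X_f$ is compact. Section \ref{subsec:ue} proves unique ergodicity. Section \ref{subsec:doubling} contains the main estimate, and Section \ref{subsec:avoid} deduces that orbits do not concentrate near graphs of translations.

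Fix a bounded metric $\dist$ on the classes of measures which charge $D_1$, compatible with vague convergence up to factors. Proposition \ref{prop:compact} implies the following. If $\xi_j$ are patches on exhausting discs and $\theta_j$ tends to an affine map $p$, then
\begin{equation}\label{eq:cty}
\dist(\theta_j^*\xi_j,\xi_jp)\to0.
\end{equation}
In particular, if $\xi$ is a patch and $\gamma$ is univalent, then locally uniformly in $t$,
\begin{equation}\label{eq:zoom}
\dist\big((\gamma^*\xi)_{t,r},\ \xi_{\gamma(t),\gamma'(t)r}\big)\to0\qquad\text{as } r\to0.
\end{equation}

A point $w$ is \emph{generic} for an invariant probability measure $\nu$ if
\begin{equation}\label{eq:generic}
\int\chi(t)F(wu_{Tt})\,dt\to\nu(F)\int\chi(t)\,dt\qquad\text{as }T\to\infty
\end{equation}
for all continuous $F$ and all $\chi\in C_c(\C)$. If $\nu$ is ergodic, almost every point is generic by Wiener's ergodic theorem. By Egorov's theorem, there are compact sets of measure close to $1$ on which, for each $F$ and $\chi$, the convergence is uniform. We call such sets \emph{uniformly generic}.

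\subsection{Unique ergodicity}\label{subsec:ue}
The following is close to the result of Glutsyuk and Lyubich mentioned in the introduction. We include a proof, in the spirit of \cite{Cou}.

\begin{prop}\label{prop:ue}
The space $X$ carries a unique invariant probability measure $m_f$. It is invariant under the whole affine group and has full support. The translation action is mixing, and the flow $(a_{e^{-\rho}})_{\rho\in\mathbb R}$ is ergodic.
\end{prop}

\begin{proof}
Let $m,m'$ be ergodic invariant probability measures, with generic points $x,x'$. Choose $R_j\to\infty$ such that $xa_{R_j}\to x_\infty$ and $x'a_{R_j}\to x'_\infty$, and set $r_j:=1/R_j$. Write $xa_{R_j}\propto\theta_j^*x_\infty$. By \eqref{eq:cty}, $xu_{R_jt}$ is asymptotic to $(x_\infty)_{\theta_j(t),r_j}$. After a change of variable, \eqref{eq:generic} becomes
$$\int\chi(t)F\big((x_\infty)_{t,r_j}\big)\,dt\to m(F)\int\chi(t)\,dt .$$
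The same holds for $x'_\infty$ and $m'$. Suppose that $\gamma$ is univalent on a disc $B$ and that $x'_\infty\propto\gamma^*x_\infty$ there. Using \eqref{eq:zoom} and test functions $\chi$ concentrated near a point, we obtain
\begin{equation}\label{eq:stab}
m'=m\,a_{\gamma'(t)}\qquad\text{for every }t\in B,
\end{equation}
where $mp$ denotes the image of $m$ under the action of $p$.

Take first $x'=x$. By Lemma \ref{lem:move}, there are two maps $\gamma_1,\gamma_2\colon D_1\to D_1$, with disjoint relatively compact images, which preserve $x_\infty$ up to factors. If both were affine, they would preserve $x_\infty$ globally by Lemma \ref{lem:cont}. They are contractions with distinct fixed points, so their commutator would be a non-trivial translation fixing $x_\infty$. This contradicts Lemma \ref{lem:unique}. So some $\gamma_i'$ is non-constant. By \eqref{eq:stab} the stabilizer of $m$ in $\C^*$ has non-empty interior, and therefore equals $\C^*$. For general $m'$, Lemma \ref{lem:move} again provides a map $\gamma$, and \eqref{eq:stab} gives $m'=m$.

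Given $x,x'\in X$, we have $x'\propto\gamma_R^*x$ on $D_R$ with $\gamma_R$ univalent, for every $R$. By Koebe's theorem, $x'$ is a limit of affine images of $x$. Hence $m_f$ has full support.

The maximal spectral type of the translations on the functions of mean zero is a measure on the dual plane. It has no atom at $0$ and is quasi-invariant under $\C^*$, so it is equivalent to area. This gives mixing. Finally, if $F\in L^2$ is invariant under positive dilations, then $\|F\circ u_s-F\|=\|F\circ u_{rs}-F\|\to0$ as $r\to0^+$. So $F$ is constant.
\end{proof}

\subsection{The doubling inequality}\label{subsec:doubling}
We consider two situations at once.
\begin{enumerate}
\item[(a)] $\xi,\xi'\in X$. We set $Q:=\C$ and $R_{\max}:=\infty$.
\item[(b)] $\xi,\xi'$ are non-proportional patches on a disc $D$, and $Q\subset D$ is compact. We let $R_{\max}$ be one third of the distance from $Q$ to $\partial D$.
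\end{enumerate}
Let $\tau$ be a non-constant holomorphic germ at $t_0\in Q$ with $\xi'\propto\tau^*\xi$ near $t_0$. Set
$$M(R):=\sup_{|t-t_0|<R}|\tau(t)-t|,$$
with $M(R)=\infty$ if $\tau$ does not extend holomorphically to this disc. Assume that $M(R)\leq R$ for some $R\leq R_{\max}$, and let $R^*$ be the supremum of such $R$. By Lemma \ref{lem:cont}, the relation $\xi'\propto\tau^*\xi$ holds on all of $\{|t-t_0|<R^*\}$.

\begin{lem}\label{lem:doubling}
There is $\kappa\in(0,1/2]$, depending only on $f$ in case \textup{(a)} and only on $\xi,\xi',Q$ in case \textup{(b)}, such that the following hold.
\begin{enumerate}
\item If $R^*<\infty$, then $M(R^*/2)\geq\kappa R^*$. If $R^*=\infty$, then $\tau$ is affine.
\item $M(2R)\leq M(R)/\kappa$ whenever $2R\leq R^*$.
\end{enumerate}
\end{lem}

\begin{proof}
If $R^*=\infty$, then $\tau$ is affine by Liouville's theorem, and $M(2R)\leq2M(R)$.

Suppose that the inequality in (1) fails for every $\kappa$. We get a sequence of data $t_j,\tau_j,R_j^*$ such that
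$$\hat\tau_j(t):=\big(\tau_j(t_j+R_j^*t)-t_j\big)/R_j^*$$
tends to the identity on $D_{1/2}$. In case (a), $\xi$ and $\xi'$ may depend on $j$. In case (b), if $R_j^*$ did not tend to $0$, a subsequence of $\tau_j$ would tend to the identity on a fixed disc. Then $\xi'\propto\xi$ on that disc, and hence on $D$, which is excluded.

So in both cases $\eta_j:=\xi_{t_j,R_j^*}$ and $\eta'_j:=\xi'_{t_j,R_j^*}$ are patches on exhausting discs. After extraction they converge to points $x,x'\in X$. As $\eta_j'\propto\hat\tau_j^*\eta_j$, the measures $x$ and $x'$ are proportional on $D_{1/2}$, so $x=x'$. Proposition \ref{prop:compact} then gives $\tilde\tau_j\to\id$ with $\eta'_j\propto\tilde\tau_j^*\eta_j$ on exhausting discs. By Lemma \ref{lem:unique}, $\tilde\tau_j$ extends $\hat\tau_j$ for large $j$. Hence $M(2R_j^*)\leq2R_j^*\leq R_{\max}$ for large $j$, which contradicts the definition of $R^*_j$. This proves (1).

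By Hadamard's three circles theorem, $M(2R)/M(R)$ is non-decreasing in $R$. So for $2R\leq R^*<\infty$ it is at most $M(R^*)/M(R^*/2)\leq1/\kappa$.
\end{proof}

The next proposition is our substitute for Ratner's H-property.

\begin{prop}\label{prop:shear}
Let $(\xi_j,\xi'_j)$ be a sequence of one of the following types.
\begin{enumerate}
\item[(a)] $\xi_j,\xi_j'\in X$, and $\xi'_j$ is not a translate of $\xi_j$.
\item[(b)] $(\xi_j,\xi'_j)=(\xi_{t_j,r_j},\xi'_{t_j,r_j})$, with $\xi,\xi',Q$ as in \textup{(b)} above, $t_j\in Q$ and $r_j\to0$.
\end{enumerate}
Assume that $(\xi_j,\xi_j')\to(x,xu_c)$, and let $H>|c|$. After extraction, there are $T_j\to\infty$ and a polynomial $q$ of degree at most $\log_2(1/\kappa)$, with $\max_{|t|\leq1}|q(t)|=H$, such that
$$\dist\big(\xi'_ju_{T_jt},\ \xi_ju_{T_jt+q(t)}\big)\to0$$
locally uniformly in $t\in\C$. In case \textup{(b)} we also have $r_jT_j\to0$.
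\end{prop}

\begin{proof}
After extraction, $\xi_j'\propto\tau_j^*\xi_j$ with $e_j:=\tau_j-\id\to c$. Lemma \ref{lem:doubling} is invariant under affine changes of coordinates, so it applies to $\tau_j$ at $0$. In case (b), $R_{\max}$ is replaced by $R_{\max}/|r_j|$. Denote the corresponding quantities by $M_j$ and $R_j^*$. For each fixed $R$ we have $M_j(R)\to|c|$. Hence $R_j^*\to\infty$.

If $R_j^*<\infty$, then $M_j(R_j^*/2)\geq\kappa R_j^*>H$ for large $j$. If $R_j^*=\infty$, then $e_j$ is affine and, by the hypothesis in (a), non-constant. In both cases there is $T_j<R_j^*/2$ with $M_j(T_j)=H$, and $T_j\to\infty$. By doubling,
\begin{equation}\label{eq:growth}
M_j(2^iT_j)\leq\kappa^{-i}H\qquad\text{whenever }2^iT_j\leq R_j^*.
\end{equation}
If $R_j^*/T_j$ were bounded along a subsequence, then so would be $M_j(R_j^*/2)\geq\kappa R_j^*$, which is false. Thus $R_j^*/T_j\to\infty$. In case (b) this gives $r_jT_j\to0$.

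By \eqref{eq:growth}, a subsequence of $e_j(T_jt)$ converges on $\C$ to a polynomial $q$ with the stated properties. Now $\xi_j'u_{T_jt}$ is the pull-back of $\xi_ju_{T_jt}$ by the map $z\mapsto z+e_j(T_jt+z)$. Since $T_j\to\infty$, this map tends to $u_{q(t)}$, locally uniformly in $t$. We conclude by \eqref{eq:cty}.
\end{proof}

\subsection{Avoiding the graphs of translations}\label{subsec:avoid}
Set $\Delta:=\bigcup_{c\in\C}\Delta_c\subset X\times X$. The union is disjoint, since the translations act freely.

\begin{prop}\label{prop:avoid}
Consider one of the following situations.
\begin{enumerate}
\item[(a)] $\xi,\xi'\in X$ are not translates of each other, $\Omega_j=D_{R_j}$ with $R_j\to\infty$, and $r_j=1$.
\item[(b)] $\xi,\xi'$ are non-proportional patches on $D$, $\Omega_j$ is a fixed disc $B\Subset D$, and $r_j\to0$.
\end{enumerate}
Let $\lambda_j$ be the image of the normalized area of $\Omega_j$ under $\Phi_j(t):=(\xi_{t,r_j},\xi'_{t,r_j})$. Then every weak limit $\lambda$ of the $\lambda_j$ satisfies $\lambda(\Delta)=0$.
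\end{prop}

\begin{proof}
Let $\Omega_j'$ be $D_{2R_j}$ in case (a), and a fixed disc $B'$ with $B\Subset B'\Subset D$ in case (b). Let $\lambda_j'$ be the image under $\Phi_j$ of the area of $\Omega_j'$, divided by $|\Omega_j|$. By Proposition \ref{prop:compact}, we may assume that $\lambda_j\to\lambda$ and $\lambda_j'\to\lambda'$, where $\lambda,\lambda'$ are finite measures on $X\times X$. There is $c_0>0$ such that every polynomial $q$ of degree at most $\log_2(1/\kappa)$ satisfies $|q|\geq\frac12\max_{\overline{D_1}}|q|$ on a proportion at least $c_0$ of $D_1$.

Fix $H>C>0$ and consider the compact sets
$$K:=\bigcup_{|c|\leq C}\Delta_c,\qquad E_H:=\bigcup_{H/2\leq|c|\leq H}\Delta_c .$$
Let $O$ be a neighbourhood of $E_H$. We claim that $K$ has an open neighbourhood $O'$ with the following property for all large $j$: each $t\in\Omega_j$ with $\Phi_j(t)\in O'$ is the centre of a disc in $\Omega_j'$, a proportion at least $c_0$ of which is mapped into $O$ by $\Phi_j$.

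Suppose not. Along a subsequence we find points $t_j\in\Omega_j$ which are the centre of no such disc, and such that $\Phi_j(t_j)$ converges to a point of $K$. Apply Proposition \ref{prop:shear}. For large $j$, the point $\Phi_j(t_j+r_jT_jt)$ lies in $O$ whenever $t\in D_1$ and $|q(t)|\geq H/2$. To reach a contradiction, it remains to see that the disc of centre $t_j$ and radius $|r_j|T_j$ lies in $\Omega_j'$. In case (b) this holds because $r_jT_j\to0$. In case (a), suppose that $T_j\geq R_j$ infinitely often. Taking $t=-t_j/T_j$, we find $|s_j|\leq H$ with $\dist(\xi',\xi u_{s_j})\to0$. Then $\xi'$ is a translate of $\xi$, which is excluded. The claim follows.

The Vitali covering lemma now gives $\lambda_j'(O)\geq(c_0/25)\lambda_j(O')$. Letting $j\to\infty$ and then shrinking $O$, we get $\lambda'(E_H)\geq(c_0/25)\lambda(K)$. The sets $E_H$ with $H=4^iC$, $i\geq1$, are pairwise disjoint, and $\lambda'$ is finite. Hence $\lambda(K)=0$, for every $C$.
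\end{proof}

\section{Joinings in the compact case}\label{sec:compact}
The main result of this section is the following.

\begin{thm}\label{thm:compact}
Assume that $J(f)=J(g)=\PP$, and let $\nu\neq m_f\times m_g$ be an ergodic invariant probability measure on $X_f\times X_g$. Then $X_f=X_g$ and $\nu$ is carried by some $\Delta_c$.
\end{thm}

Section \ref{subsec:finite} shows that $\nu$ has finite fibres and can be made invariant under dilations. Section \ref{subsec:alg} derives the algebraic relation.

\subsection{Finite fibres and invariance under dilations}\label{subsec:finite}
With Theorem \ref{thm:higher} in mind, we allow several factors. Set
$$Z:=X_{f_1}\times\dots\times X_{f_{n-1}},\qquad\zeta:=m_{f_1}\times\dots\times m_{f_{n-1}},\qquad Y:=X_{f_n}.$$
Let $G$ be the connected group of $n$-tuples of affine maps with a common slope. It acts on $Z\times Y$, preserves $\zeta$, and normalizes the diagonal translations. The elements $v_s:=(\id,\dots,\id,u_s)$ form a normal subgroup $\mathcal V$ of $G$.

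\begin{prop}\label{prop:finite}
Let $\nu\neq\zeta\times m_{f_n}$ be an ergodic invariant probability measure on $Z\times Y$ which projects to $\zeta$, and let $\Sigma$ be its stabilizer in $G$.
\begin{enumerate}
\item There is $k\geq1$ such that, for almost every $z\in Z$, the conditional measure $\nu_z$ is uniform on a set $\Upsilon(z)\subset Y$ of $k$ points.
\item $\Sigma\cap\mathcal V$ is trivial and $G=\Sigma\mathcal V$.
\item For some $s$, the measure $\nu v_s$ is invariant under all the dilations $\delta_c:=(a_c,\dots,a_c)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\nu v_s=\nu$ with $s\neq0$. Then the $\nu_z$ are $u_s$-invariant. Their average is $m_{f_n}$, which is ergodic for $u_s$ by mixing. So $\nu_z=m_{f_n}$ almost everywhere, contrary to our assumption. Hence $\Sigma\cap\mathcal V$ is trivial.

Let $K$ be uniformly generic for $\nu$. We first prove the following.

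\smallskip\noindent\emph{Claim.} Let $b_j\to1$ in $G$. Let $(z_j,y_j)\in K$ and $(z_j,y_j')\in Kb_j$, with $\dist(y_j,y_j')\to0$. Then for large $j$ we have $y_j'=y_ju_{s_j}$ for some $s_j$, and $\nu b_j=\nu v_{s_j}$.
\smallskip

If $y_j'=y_ju_{s_j}$, then $(z_j,y_j')$ is generic both for $\nu b_j$ and for $\nu v_{s_j}$, so these measures are equal. Suppose that, along a subsequence, $y_j'$ is not a translate of $y_j$. Apply Proposition \ref{prop:shear} with $c=0$ and $H=1$, and consider
$$I_j:=\int\chi(t)\,F(z_ju_{T_jt},y_j'u_{T_jt})\,dt .$$
Write $(z_j,y_j')=w_jb_j$ with $w_j\in K$, and let $c_j\to1$ be the slope of $b_j$. Then $w_jb_ju_{T_jt}=w_ju_{c_jT_jt}b_j$, so uniform genericity gives $I_j\to\nu(F)\int\chi$. On the other hand, Proposition \ref{prop:shear} and the uniform genericity of the points $(z_j,y_j)$ give
$$I_j\to\int\chi(t)\,(\nu v_{q(t)})(F)\,dt .$$
As $\chi$ and $F$ are arbitrary, $\nu v_{q(t)}=\nu$ for all $t$. Since $q\neq0$, this is a contradiction, and the claim is proved.

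Take $b_j=1$. Then $\nu=\nu v_{s_j}$, so $s_j=0$ and $y_j=y_j'$ for large $j$. Hence the fibres of $K$ over $Z$ are finite, and $\nu_z$ has atoms for a set of $z$ of positive measure. The function $(z,y)\mapsto\nu_z(\{y\})$ is invariant, so it is almost everywhere equal to a positive constant. This proves (1).

By Lusin's theorem, we can choose $K$ and a compact set $K'\subset Z$ with $\zeta(K')>1/2$ such that $\Upsilon$ is continuous on $K'$ and $\{z\}\times\Upsilon(z)\subset K$ for all $z\in K'$. Let $b_j\to1$. Since $\zeta$ is $G$-invariant, there are points $z_j\in K'\cap K'b_j$. By continuity, there are $y_j\in\Upsilon(z_j)$ and $y_j'\in\Upsilon(z_jb_j^{-1})b_j$ with $\dist(y_j,y_j')\to0$. The claim shows that $b_j\in\Sigma\mathcal V$ for large $j$. So the subgroup $\Sigma\mathcal V$ contains a neighbourhood of the identity. As $G$ is connected, (2) follows.

By (2), $\Sigma$ contains an element $\delta_2v_s$, and this element is conjugate to $\delta_2$ under $\mathcal V$. After replacing $\nu$ by its image under an element of $\mathcal V$, we may assume that $\delta_2\in\Sigma$. For any $c$, some $\delta_cv_{s'}$ lies in $\Sigma$. Its commutator with $\delta_2$ lies in $\Sigma\cap\mathcal V$, so it is trivial. This forces $s'=0$ and proves (3).
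\end{proof}

\subsection{From finite fibres to an algebraic curve}\label{subsec:alg}
We now take $Z=X_f$ and $Y=X_g$. By Proposition \ref{prop:finite}, we may assume that $\nu$ is invariant under the diagonal action of the whole affine group.

\begin{lem}\label{lem:permute}
For $m_f$-almost every $x$ the following holds. Let $\gamma\colon D_1\to D_1$ be univalent, with $\gamma^*x\propto x$ on $D_1$. Then $\gamma^*$ permutes, up to factors, the restrictions to $D_1$ of the $k$ elements of $\Upsilon(x)$.
\end{lem}

\begin{proof}
Let $K_i\subset X_f$ be compact sets on which $\Upsilon$ is continuous, with $m_f(K_i)\to1$. Call an affine map $p$ \emph{good} for $x$ if
\begin{itemize}
\item for each $i$, the set of $\rho>0$ with $xpa_{e^{-\rho}}\in K_i$ has density $m_f(K_i)$;
\item $\Upsilon(xpa_{e^{-\rho}})=\Upsilon(x)pa_{e^{-\rho}}$ for almost every $\rho$.
\end{itemize}
By the affine invariance of $\nu$, Proposition \ref{prop:ue}, and the theorems of Birkhoff and Fubini, for almost every $x$ almost every $p$ is good. Fix such an $x$, a map $\gamma$ as in the statement, and $y'\in\Upsilon(x)$.

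Choose $v\in\C^*$ such that, for almost every $t\in D_1$, both $u_ta_v$ and $u_{\gamma(t)}a_{\gamma'(t)v}$ are good. Write $r=ve^{-\rho}$. By \eqref{eq:zoom}, the points $x_{t,r}$ and $x_{\gamma(t),\gamma'(t)r}$ are asymptotic as $\rho\to\infty$. Both lie in $K_i$ for a set of $\rho$ of lower density at least $2m_f(K_i)-1$. Hence the Hausdorff distance between their images under $\Upsilon$ tends to $0$ in Ces\`aro mean. Using goodness, and \eqref{eq:zoom} for the elements of $\Upsilon(x)$, we find that
$$\phi(t,\rho):=\min_{y\in\Upsilon(x)}\dist\big(y'_{t,r},(\gamma^*y)_{t,r}\big)$$
tends to $0$ in Ces\`aro mean, for almost every $t$. By dominated convergence, there are $\rho_j\to\infty$ with $\int_{D_{1/2}}\phi(t,\rho_j)\,dt\to0$.

So for some $y\in\Upsilon(x)$, a weak limit of the laws of $(y'_{t,r_j},(\gamma^*y)_{t,r_j})$, with $t\in D_{1/2}$ and $r_j=ve^{-\rho_j}$, gives mass at least $1/k$ to the diagonal. By Proposition \ref{prop:avoid}(b), applied to $g$, we have $y'\propto\gamma^*y$ on $D_1$. Distinct elements of $\Upsilon(x)$ are not proportional on $D_1$, by Lemma \ref{lem:cont}. Hence $y'\mapsto y$ is a bijection.
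\end{proof}

\begin{lem}\label{lem:horseshoe}
Let $\alpha,\beta\colon D_2\to\PP$ be univalent. Let $\gamma_1,\gamma_2\colon D_1\to D_1$ be univalent, with disjoint relatively compact images. Assume that, on $D_1$ and for $i=1,2$, we have
$$f^{n_i}\circ\alpha\circ\gamma_i=\alpha\ \text{ for some } n_i\geq1,\qquad\text{and}\qquad\gamma_i^*(\beta^*\mu_g)\propto\beta^*\mu_g .$$
Then $\alpha^*\mu_f\propto\beta^*\mu_g$ on $D_1$.
\end{lem}

\begin{proof}
For a word $w=i_1\cdots i_l$ in the letters $1,2$, set $\gamma_w:=\gamma_{i_1}\circ\dots\circ\gamma_{i_l}$. Say that two maps $h,h'\colon D_1\to\PP$ are equivalent if $g^m\circ h=g^{m'}\circ h'$ for some $m,m'\geq0$. We first show that the maps $\beta\gamma_w$ fall into finitely many classes.

Otherwise, choose words $w_j$ giving distinct classes. Their lengths tend to infinity, so the diameters of the sets $\gamma_{w_j}(D_1)$ tend to $0$. After conjugating $g$ by a M\"obius map, $\beta(D_1)$ is bounded. Write $\beta\gamma_{w_j}=z_j+\rho_j\iota_j$, with $\iota_j$ univalent, $\iota_j(0)=0$ and $\iota_j'(0)=1$. By Koebe's theorem and Lemma \ref{lem:zalcman}, after extraction there are $k_j$ such that $h_j:=g^{k_j}\beta\gamma_{w_j}$ converges to a non-constant map $h_\infty$. All the measures $h_j^*\mu_g$, and hence also $h_\infty^*\mu_g$, are proportional to $\beta^*\mu_g$. Theorem \ref{thm:input}(1), applied to $h_j\circ h_\infty^{-1}$ on a small disc, gives $h_j=h_\infty$ for large $j$. This is a contradiction.

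Composition on the right with $\gamma_1$ and $\gamma_2$ acts on this finite set of classes. Choose $h=\beta\gamma_w$ whose class lies in a minimal non-empty subset stable under both operations. Then there are words $v_1,v_2$, where $v_i$ begins with the letter $i$, such that
$$g^{m_i}\circ h\circ\gamma_{v_i}=g^{m_i'}\circ h\qquad(i=1,2).$$
Since $\mu_g$ has full support, $\mu_g(h\gamma_{v_i}(D_1))<\mu_g(h(D_1))$. Pulling back $\mu_g$ by both sides and comparing masses, we get $b_i:=m_i-m'_i\geq1$. Set $\tilde h:=g^m\circ h$ with $m:=\max(m_1',m_2')$. Then $g^{b_i}\circ\tilde h\circ\gamma_{v_i}=\tilde h$.

Consider the two words $v_1v_2$ and $v_2v_1$. They contain each letter the same number of times. So there is $a\geq1$ such that, with $b:=b_1+b_2$, both words $v$ satisfy
$$f^a\circ\alpha\circ\gamma_v=\alpha\qquad\text{and}\qquad g^b\circ\tilde h\circ\gamma_v=\tilde h .$$
Let $U:=\alpha(D_1)$, and let $U'$ be the union of the two disjoint sets $\alpha\gamma_v(D_1)\Subset U$. The map $f^a\colon U'\to U$ is two-to-one, and it has a repelling fixed point by the Schwarz lemma. The map $\sigma:=\tilde h\circ\alpha^{-1}$ satisfies $\sigma\circ f^a=g^b\circ\sigma$ on $U'$. By Theorem \ref{thm:input}(3), its graph lies in a curve invariant under $f^a\times g^b$. Lemma \ref{lem:cont} now gives $\alpha^*\mu_f\propto\tilde h^*\mu_g\propto\beta^*\mu_g$.
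\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By Proposition \ref{prop:ue}, the marginals of $\nu$ are $m_f$ and $m_g$. After translating the second coordinate, we are in the setting of Lemma \ref{lem:permute}. Take $x$ as in that lemma and $y\in\Upsilon(x)$. Write $x\propto\alpha^*\mu_f$ and $y\propto\beta^*\mu_g$ on $D_2$. Lemma \ref{lem:move} gives two maps $\gamma_i=\alpha^{-1}\circ f^{-n_i}\circ\alpha\colon D_1\to D_1$ with disjoint relatively compact images. They preserve $x$ up to factors. By Lemma \ref{lem:permute}, their iterates of order $k!$ preserve $y$ up to factors. Lemma \ref{lem:horseshoe}, applied to these iterates, gives $x\propto y$ on $D_1$. Hence $x=y$ by Lemma \ref{lem:cont}. So $\nu$ is carried by the diagonal, and $X_f=X_g$ by Corollary \ref{cor:related}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
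Suppose that one of the Julia sets is not $\PP$. By Theorem \ref{thm:noncompact}, $X_f=X_g$ and $y=xu_{c(x,y)}$ almost everywhere. Since the translations act freely, $c(x,y)$ is well defined and invariant, and hence constant by ergodicity. If both Julia sets are $\PP$, then $\nu$ is finite and Theorem \ref{thm:compact} applies. Whenever $X_f=X_g$, the two maps are related by Corollary \ref{cor:related}.

Finally, a translation orbit is a disjoint union of infinitely many translates of one set, so it is null for any invariant probability measure. Hence
\begin{equation}\label{eq:null}
(m_f\times m_g)(\{(x,y):y\text{ is a translate of }x\})=0,
\end{equation}
and the two cases exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
The projection of $\nu$ to any two coordinates is ergodic, so it is a product or is carried by a graph $\Delta_c$. The second possibility defines an equivalence relation on the indices. Keeping one index in each class, we are reduced to showing that $\nu$ is the product measure if its coordinates are pairwise independent.

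We argue by induction on $n\geq3$. The first $n-1$ coordinates are independent. If $\nu$ is not the product, Proposition \ref{prop:finite} applies. After translating the last coordinate, the stabilizer $\Sigma$ contains all the $\delta_c$. For $i<n$ and $s\in\C$, it also contains a unique element which acts by $u_s$ on the $i$-th coordinate, by some $u_{\ell_i(s)}$ on the last one, and trivially on the others. Conjugating by $\delta_c$ gives $\ell_i(cs)=c\ell_i(s)$. Since $\Sigma$ contains the diagonal translations, $\sum_i\ell_i(s)=s$. So we may assume that $\ell_1(s)=\ell s$ with $\ell\neq0$.

Condition on $(x_2,\dots,x_{n-1})$. Almost every conditional law of $(x_1,x_na_\ell)$ is invariant under the diagonal translations, and it is carried by a set with finite fibres over $x_1$. Such a set is null for $m_{f_1}\times m_{f_n}$. By Theorem \ref{thm:compact}, almost every ergodic component of this law is therefore carried by the graph of a translation. Thus $x_na_\ell$ is almost surely a translate of $x_1$. But $(x_1,x_na_\ell)$ has law $m_{f_1}\times m_{f_n}$, by pairwise independence and Proposition \ref{prop:ue}. This contradicts \eqref{eq:null}.
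\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
In (2), the functions $\alpha_i$ are locally univalent with values outside $P_{f_i}$, except at finitely many points. We may therefore replace $D$ by a disc $B$ such that all the $\alpha_i^*\mu_{f_i}$ are patches on a larger disc. By Lemma \ref{lem:cont}, no two of them are proportional there.

In both (1) and (2), the laws are relatively compact by Proposition \ref{prop:compact}, and every weak limit $\lambda$ is carried by $\prod_iX_{f_i}$. It is invariant, because the discs $D_R$ and $r^{-1}B$ are asymptotically invariant under each translation. Fix $i\neq j$. If $f_i$ and $f_j$ are not related, then $X_{f_i}\cap X_{f_j}=\emptyset$. If they are related, then by Corollary \ref{cor:related} Proposition \ref{prop:avoid} applies to the $i$-th and $j$-th coordinates. In either case, these coordinates are $\lambda$-almost surely not translates of each other. By Theorem \ref{thm:higher}, almost every ergodic component of $\lambda$ equals $m$. Hence $\lambda=m$. The density in (1) follows, since $m$ has full support.
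\end{proof}

\section{Further directions and questions}\label{sec:further}

\subsection{Non-uniform hyperbolicity}
Subhyperbolicity provides the compactness in Proposition \ref{prop:compact}, which Lemma \ref{lem:doubling} uses at a scale $R^*$ that we cannot choose. For Collet--Eckmann maps one expects such compactness only at most scales. We do not know whether Theorem \ref{thm:main} extends to them.

\subsection{Higher dimension}
For an endomorphism of $\mathbb P^k$, the blow-ups of the equilibrium measure must be taken along the Lyapunov filtration. It would be interesting to identify the resulting unipotent action and to classify its joinings.

\end{document}
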